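```latex
\documentclass[12pt]{amsart}
\usepackage{times,amsfonts,amsmath,amssymb,amsthm,mathrsfs}

\newcommand\Prob{{\mathbb P}}
\newcommand\Exp{{\mathbb E}}
\newcommand\Conf{{\mathrm{Conf}}}
\newcommand\Pol{{\mathrm{Pol}}}
\newcommand\scrJ{{\mathscr J}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[A Kakutani Theorem for Determinantal Measures]{A Kakutani Theorem for Determinantal Measures and the Quasi-Symmetries of the Infinite Bessel Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hellinger integral of two determinantal measures with integrable projection kernels, continuous or discrete, is shown to be a Fredholm determinant: in a suitable gauge, it is the product of the cosines of the angles between the ranges of the projections. Two such measures are equivalent if the projections have, up to gauge, a Hilbert--Schmidt difference and relative index zero, and are mutually singular otherwise. For these kernels this solves a problem of Olshanski. The same result is proved for rigid processes of Ginibre type. As an application, all increasing homeomorphisms are found that preserve the measure class of the sine process or of a Bessel process, finite or infinite.
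\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Informal outline of the main results}

The ergodic decomposition of the Pickrell measure with parameter $s$ is given by the Bessel process $\mathbb B^{(s)}$, which is an infinite measure if $s\le -1$ (Bufetov \cite{B1,B3}). At the end of \cite{B3} these processes are shown to be pairwise singular. The proof, like that of Borodin and Olshanski \cite{BO}, returns to the space of matrices, where the Pickrell measure is an infinite product, and applies Kakutani's theorem \cite{Kak}.

A determinantal measure does not usually come with a product structure. Olshanski \cite{O1} asked whether the equivalence or singularity of two determinantal measures can be decided from their kernels. We answer this question for integrable projection kernels by computing the Hellinger integral. The result has the form of Kakutani's product:
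$$
\int\sqrt{d\Prob_{\Pi_1}\,d\Prob_{\Pi_2}}=\prod_j\cos\theta_j ,
$$
where the $\theta_j$ are the angles between the ranges of $\Pi_1$ and $\Pi_2$, taken in a suitable gauge. No smoothness, decay or asymptotics of the kernels is assumed. An infinite determinantal measure such as $\mathbb B^{(s)}$ is equivalent to a finite one, so the resulting criterion applies to it as well.

In finite rank the formula is the Cauchy--Binet identity. Passing to the limit only gives the inequality $\ge$, because the information that distinguishes the approximating measures might escape to infinity. The opposite inequality is obtained by conditioning on the configuration outside a bounded set.

\subsection{Notation and definitions}

Let $E$ be a locally compact separable metric space with a Radon measure $\mu$. Relatively compact sets are called bounded. Fix an exhaustion $B_1\subset B_2\subset\dots$ of $E$ by bounded open sets. Subsets $E$ of $\mathbb R$ or $\mathbb C$ are always assumed closed, and for them $B_m=E\cap\{|z|<m\}$.

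A locally trace-class orthogonal projection $\Pi$ in $L_2(E,\mu)$ induces a probability measure $\Prob_\Pi$ on the space $\Conf(E)$ of configurations. It is determined by
$$
\Exp\,\Psi_h=\det(1+(h-1)\Pi),\qquad \Psi_h(X)=\prod_{x\in X}h(x),
$$
where $h$ is bounded and $h-1$ has bounded support. Such determinants are computed in $L_2$ of a sufficiently large bounded set. The letter $\Pi$ always stands for a projection of this kind, and $L$ for its range. We write $\Prob_i=\Prob_{\Pi_i}$. A {\it gauge} is a Borel function $u$ with $|u|=1$; the projections $\Pi$ and $u\Pi\bar u$ induce the same measure.

The Hellinger integral $\Hel(\Prob_1,\Prob_2)=\int\sqrt{d\Prob_1d\Prob_2}$ vanishes exactly when the measures are mutually singular. Set
$$
D(\Pi_1,\Pi_2)=\det\bigl(1-(\Pi_1-\Pi_2)^2\bigr)^{1/4}
$$
if $\Pi_1-\Pi_2$ is Hilbert--Schmidt, and $D(\Pi_1,\Pi_2)=0$ otherwise. The index of two orthogonal projections with compact difference is
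$$
\ind(\Pi_1,\Pi_2)=\dim (L_1\cap L_2^\perp)-\dim (L_1^\perp\cap L_2).
$$
It is the Fredholm index of $\Pi_2\colon L_1\to L_2$. It is therefore stable under norm-continuous deformations, additive under orthogonal sums, and additive along chains of projections, see \cite{ASS}. We write $\Pi_1\approx\Pi_2$ if the difference is Hilbert--Schmidt and the index is zero.

We shall use the following properties of a projection $\Pi$.
\begin{enumerate}
\item It is {\it nondegenerate} if $\Pi(x,x)>0$ and $\Pi(x,x)\mu(\{x\})<1$ almost everywhere. Thus no set of positive measure is almost surely empty, and no atom is almost surely occupied.
\item It is {\it rigid} \cite{GP} if, for every bounded Borel set $B$, the number $\#(X\cap B)$ is almost surely a function of $X\setminus B$. It is {\it tolerant} if, given $X\setminus B$ and $\#(X\cap B)=N$, the conditional law of $X\cap B$ is almost surely equivalent to $\mu^{\otimes N}$ on the $N$-point subsets of $B$.
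\item It is {\it integrable} if $E\subset\mathbb R$, its kernel is real, and
$$
(x-y)\Pi(x,y)=a(x)b(y)-b(x)a(y)
$$
for some Borel functions $a,b$. Examples are the Christoffel--Darboux, sine, Airy, Bessel and de Branges kernels, the discrete sine and Bessel kernels, and the Gamma kernel.
\item It has the {\it division property} if $E\subset\mathbb C$ and there exist $p\in\mathbb C$, not an atom of $\mu$, and a closed subspace $L'\subset L$ of codimension at most one such that $f/(z-p)\in L$ for all $f\in L'$. Examples are the Ginibre kernel and the kernels of weighted Fock spaces.
\item It is a {\it Chebyshev projection} if $E\subset\mathbb R$ and $\Pi$ is a limit, in trace norm on bounded sets, of projections onto Chebyshev subspaces. A finite-dimensional subspace is called Chebyshev if it has a basis with $\det(f_j(x_k))\ge0$ for almost all $x_1<\dots<x_N$.
\end{enumerate}
Let $\Pol_N$ be the space of polynomials of degree less than $N$. The spaces $\rho\,\Pol_N$ with $\rho\ge0$ are Chebyshev, and so are the spans of the first eigenfunctions of a Sturm--Liouville problem. Unlike integrability, the Chebyshev property survives monotone changes of variable.

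\subsection{Formulation of the main results}

\begin{theorem}\label{main}
Let $\Pi_1,\Pi_2$ be nondegenerate. Assume that both are integrable or, more generally, that both are rigid and have the division property. Then
\begin{enumerate}
\item we have
$$
\Hel(\Prob_1,\Prob_2)=\max_u D(\Pi_1,u\Pi_2\bar u),
$$
the maximum being taken over all gauges;
\item the measures $\Prob_1,\Prob_2$ are equivalent if $\Pi_1\approx u\Pi_2\bar u$ for some gauge $u$, and are mutually singular otherwise;
\item in the case of equivalence there is a nowhere vanishing function $g$ on $E$ such that, for every $m$ and a suitable function $c_m$,
$$
\frac{d\Prob_2}{d\Prob_1}(X)=c_m(X\setminus B_m)\prod_{x\in X\cap B_m}|g(x)|^2 .
$$
\end{enumerate}
\end{theorem}

By the last claim, multiplicative functionals are the only source of absolute continuity in this class. The next two theorems require neither integrability nor a gauge.

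\begin{theorem}\label{cheb}
If $\Pi_1,\Pi_2$ are rigid Chebyshev projections, then
\begin{equation}\label{formula}
\Hel(\Prob_1,\Prob_2)=D(\Pi_1,\Pi_2).
\end{equation}
If they are also tolerant, then $\Prob_1,\Prob_2$ are equivalent when $\Pi_1\approx\Pi_2$ and mutually singular otherwise.
\end{theorem}

\begin{theorem}\label{mult}
Let $E$ be arbitrary, let $\Pi_1$ be rigid, and let $L_2=gL_1$, where $g$ is a positive function bounded away from zero and infinity. Then \eqref{formula} holds. The measures $\Prob_1,\Prob_2$ are mutually singular if and only if
$$
\iint|g(x)-g(y)|^2|\Pi_1(x,y)|^2d\mu(x)d\mu(y)=+\infty .
$$
\end{theorem}

We give two applications in which the criterion becomes explicit. Set
$$
\|f\|_{1/2}^2=\iint_{\mathbb R^2}\frac{|f(x)-f(y)|^2}{(x-y)^2}\,dxdy .
$$
If $\varphi$ is a continuous real function such that $e^{2i\varphi}$ extends to a nonconstant meromorphic inner function of the upper half-plane, then the de Branges kernel
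$$
\Pi_\varphi(x,y)=\frac{\sin(\varphi(x)-\varphi(y))}{\pi(x-y)}
$$
defines a projection in $L_2(\mathbb R)$.

\begin{corollary}\label{debranges}
The measures induced by $\Pi_{\varphi_1}$ and $\Pi_{\varphi_2}$ are equivalent if $\|\varphi_1-\varphi_2\|_{1/2}<+\infty$ and mutually singular otherwise.
\end{corollary}

In other words, equivalence holds exactly when the difference of the first intensities has finite logarithmic energy.

\begin{theorem}\label{quasi}
Let $\mathbb B$ be either the sine process on $E=\mathbb R$, or the process $\mathbb B^{(s)}$ of \cite{B1,B3}, with arbitrary $s\in\mathbb R$, written in the coordinate $t=2/\sqrt x$ on $E=[0,+\infty)$. Let $F$ be an increasing homeomorphism of $E$; in the second case extend it to an odd function on $\mathbb R$. Put $h(t)=F(t)-t$. Then $F$ preserves the measure class of $\mathbb B$ if and only if $F$ and $F^{-1}$ are locally absolutely continuous and
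\begin{equation}\label{cond}
\int_{\mathbb R}\bigl(\sqrt{F'(t)}-1\bigr)^2dt+
\iint_{\mathbb R^2}\frac{(h(t)-h(t'))^2}{1+(t-t')^2}\,dtdt'<+\infty .
\end{equation}
\end{theorem}

{\bf Remark.} We do not solve Olshanski's problem for arbitrary projections, and for them the criterion of Theorem \ref{main} is false. Let $L(z)\subset\mathbb C^4$ be spanned by $(1,0,1,1)$ and $(0,1,1,z)$, and take $L_1=\bigoplus_n L(2)$, $L_2=\bigoplus_n L(2+in^{-1/2})$. The probabilities in the $n$-th block are bounded below and differ by $O(1/n)$, so the measures are equivalent by Kakutani's theorem. But $z$ is a gauge-invariant ratio of products of minors. In every gauge the $n$-th blocks of the projections therefore differ by at least $cn^{-1/2}$, and $D=0$.

Rigidity cannot be omitted from Theorem \ref{mult} either. Let $L_1$ be the Bergman space of the unit disc and $g(z)=|2+z|$. Then $L_2\ne L_1$, while the two projections differ by a gauge.

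\subsection{Historical remarks}

Olshanski \cite{O1} proved the quasi-invariance of the Gamma process under finite permutations. For integrable kernels satisfying regularity and growth assumptions, Bufetov proved quasi-invariance under compactly supported diffeomorphisms \cite{BQuasi}, rigidity \cite{BRig}, and the description of conditional measures as orthogonal polynomial ensembles \cite{BCond}. The division property comes from these papers, and Proposition \ref{ope} below is a version of the last result without those assumptions. De Branges kernels were treated by Bufetov and Shirai \cite{BS}. The Palm measures of processes of Ginibre type were compared by Osada and Shirai \cite{OS} and by Bufetov and Qiu \cite{BQ}. These results concern local modifications of a given process.

The closest earlier work is Olshanski's paper \cite{O2}. The quantity $D$ is the modulus of the inner product of two fermionic vacuum vectors, and the Hilbert--Schmidt condition is that of Shale and Stinespring \cite{SS}. On a discrete phase space, Olshanski proposed to recover the fermionic state from the measure. He did so for discrete orthogonal polynomial ensembles and several of their limits, and deduced the alternative between equivalence and singularity for some of these processes. The idea that the fermionic criterion should govern the measures is due to him.

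Our proof relies on the conditional kernels of Bufetov, Qiu and Shamov \cite{BQS}. Lemma \ref{variational} is a determinantal form of Alberti's variational formula for the transition probability \cite{Al}. The lower bound of Proposition \ref{lower} is elementary; for related estimates see Baraud \cite{Ba}.

\subsection{Organization of the paper}

Section 2 contains the lower bound for the Hellinger integral and a sufficient condition for equivalence. In Section 3 we prove the matching upper bound for pairs of projections whose conditional wave functions have the same phase. This condition is verified in Section 4 for Theorems \ref{cheb} and \ref{mult}, and in Section 5 for Theorem \ref{main}. Section 6 treats the infinite Bessel process and the two applications.

\section{The lower bound and the alternative}

\subsection{Angles between subspaces}

Let $\Delta=\Pi_1-\Pi_2$ be compact. By \cite{Hal}, the space $L_2(E,\mu)$ is the orthogonal sum of the four intersections of $L_1,L_1^\perp$ with $L_2,L_2^\perp$ and of a family of planes. In the $j$-th plane, $\Pi_1$ and $\Pi_2$ project onto unit vectors $u_j$ and $v_j$ with $\langle u_j,v_j\rangle=\cos\theta_j\in(0,1)$, and $\Delta$ has eigenvalues $\pm\sin\theta_j$. Thus $D=\prod\cos\theta_j$ if $L_1\cap L_2^\perp=L_1^\perp\cap L_2=0$, and $D=0$ otherwise.

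\begin{lemma}\label{variational}
Let $M$ range over the positive invertible operators such that $M-1$ has finite rank. For any $\Pi_1,\Pi_2$ we have
$$
\inf_M\ \det(1+(M-1)\Pi_1)\det(1+(M^{-1}-1)\Pi_2)\le D(\Pi_1,\Pi_2)^2 .
$$
\end{lemma}

Proof. Suppose that $\Delta$ is not Hilbert--Schmidt. Take an orthogonal projection $Q$ of finite rank and set $A=-Q\Delta Q/4$, $M=e^A$. We have $e^{\pm A}-1\le\pm A+A^2$, and $\det(1+T)\le e^{\tr T}$ for self-adjoint $T\ge-1$. The product in question is therefore at most
$$
\exp(\tr A\Delta+2\tr A^2)=\exp\bigl(-\|Q\Delta Q\|_{HS}^2/8\bigr),
$$
which can be made arbitrarily small.

Now let $\Delta$ be Hilbert--Schmidt. If $L_1\cap L_2^\perp$ or $L_1^\perp\cap L_2$ contains a line, let $M$ be a very small or, respectively, a very large scalar on that line and the identity on its complement; the infimum is zero. Otherwise, in each of the first $n$ planes let $M$ be the sum of $\langle\cdot,v_j\rangle v_j/\cos\theta_j$ and the projection onto the line orthogonal to $u_j$, and let $M=1$ elsewhere. Then $Mu_j=v_j$, and each determinant equals $\prod_{j\le n}\cos\theta_j$. \qed

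\begin{proposition}\label{lower}
For any $\Pi_1,\Pi_2$ we have $\Hel(\Prob_1,\Prob_2)\ge D(\Pi_1,\Pi_2)$.
\end{proposition}

Proof. Assume $D>0$. Adjoining a basis of $L_1\cap L_2$, we obtain orthonormal bases $u_j$ of $L_1$ and $v_j$ of $L_2$ with $\langle u_j,v_k\rangle=\delta_{jk}\cos\theta_j$. The projections onto the first $n$ vectors induce measures $\Prob_1^{(n)},\Prob_2^{(n)}$ with densities $|\det u_j(x_k)|^2/n!$ and $|\det v_j(x_k)|^2/n!$. By the Cauchy--Binet identity, their Hellinger integral is at least $|\det\langle u_j,v_k\rangle|\ge D$.

These projections converge to $\Pi_1,\Pi_2$ in trace norm on bounded sets. Hence $\Prob_i^{(n)}(Z)\to\Prob_i(Z)$ for every event $Z$ determined by the numbers of particles in finitely many bounded sets. For any finite partition into such events we obtain $\sum_Z\sqrt{\Prob_1(Z)\Prob_2(Z)}\ge D$. These events form a generating algebra, so the infimum of the sums is $\Hel(\Prob_1,\Prob_2)$. \qed

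\subsection{Tolerant measures}

The tail $\sigma$-algebra $\bigcap_m\sigma(X\setminus B_m)$ is trivial for every $\Prob_\Pi$, see \cite{Ly,OO,BQS}. Consider also the $\sigma$-algebra
$$
\mathscr S=\bigcap_m\sigma\bigl(X\setminus B_m,\ \#(X\cap B_m)\bigr).
$$
For a rigid measure it agrees with the tail $\sigma$-algebra up to null sets, and is therefore trivial too.

\begin{proposition}\label{alternative}
Let $\Pi_1,\Pi_2$ be tolerant.
\begin{enumerate}
\item If both are rigid, then $\Prob_1,\Prob_2$ are equivalent or mutually singular.
\item If $\Pi_1\approx\Pi_2$, then $\Prob_1,\Prob_2$ are equivalent.
\end{enumerate}
\end{proposition}

Proof. Suppose that $\Prob_1(Z)=0<\Prob_2(Z)$. Let $Z_m$ be the set of those $X$ for which the subsets $S\subset B_m$ of cardinality $N=\#(X\cap B_m)$ with $S\cup(X\setminus B_m)\in Z$ form a set of positive $\mu^{\otimes N}$-measure. By tolerance, $\Prob_1(Z_m)=0$ and $\Prob_2(Z\setminus Z_m)=0$. The event $\limsup Z_m\in\mathscr S$ is thus null for $\Prob_1$ and not null for $\Prob_2$. In the rigid case it has full $\Prob_2$-measure, which proves the first claim.

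For the second claim it now suffices to show that $\Prob_1=\Prob_2$ on $\mathscr S$. Rotate $u_j$ into $v_j$ and interchange the spaces $L_1\cap L_2^\perp$ and $L_1^\perp\cap L_2$, which have the same finite dimension. This gives a self-adjoint Hilbert--Schmidt operator $A$ with $e^{iA}\Pi_1e^{-iA}=\Pi_2$. Set
$$
U_m=\exp(i\chi_{B_m}A\chi_{B_m}),\qquad \Pi^{(m)}=U_m\Pi_1U_m^* .
$$
The operator $U_m$ commutes with all functions that are constant on $B_m$, whence $\Prob_{\Pi^{(m)}}=\Prob_1$ on $\mathscr S$. On the other hand, $\|\Pi^{(m)}-\Pi_2\|_{HS}\to0$. By Proposition \ref{lower}, $\Hel(\Prob_{\Pi^{(m)}},\Prob_2)\to1$, that is, $\Prob_{\Pi^{(m)}}\to\Prob_2$ in total variation. \qed

\section{Conditional kernels and the upper bound}

\subsection{Conditional kernels}

Choose Borel representatives of an orthonormal basis of $L$. After a null set is removed from $E$, the functions in $L$ have values at all points, and evaluation is continuous. We use the following two results of \cite{BQS}; the first is based on \cite{ST,B1}.

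(A) Let $W$ be a bounded Borel set. For $\Prob_\Pi$-almost every $X$, the space
$$
L^{X,W}=\chi_{E\setminus W}\{f\in L:\ f=0\text{ on }X\cap W\}
$$
is closed, and the projection $\Pi^{X,W}$ onto it induces the conditional law of $X\setminus W$ given $X\cap W$.

(B) Let $B$ be a bounded Borel set and $W_n=B_n\setminus B$. Almost surely, $\chi_B\Pi^{X,W_n}\chi_B$ converges in trace norm to a positive contraction $\Pi^X_B$ of $L_2(B)$. This operator depends only on $X\setminus B$ and is a kernel of the conditional law of $X\cap B$ given $X\setminus B$, which is determinantal.

We need to average conditional kernels against operators that are not multiplication operators. The next lemma is a form of the local property of \cite{BQS}.

\begin{lemma}\label{average}
Let $A$ be a bounded operator in $L_2(B)$, extended by zero. Let $h$ be a bounded function equal to $1$ on $B$ and outside a bounded set. Then
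\begin{equation}\label{av}
\Exp\bigl[\Psi_h\det(1+A\Pi_B^X)\bigr]=\det\bigl(1+(A+h-1)\Pi\bigr).
\end{equation}
These identities determine $\Pi^X_B$ almost surely as a function of $X\setminus B$.
\end{lemma}

Proof. First let $A$ be self-adjoint and of finite rank. An eigenbasis of $A$ identifies $L_2(B)$ with $\ell_2$ of a countable set. Replace $B$ by this set and leave $E\setminus B$ as it is. The law of $X\cap W_n$ and the spaces $L^{X,W_n}$ are not affected, while $A$ becomes the multiplication by a finitely supported function $a$. Let $W_n$ contain the support of $h-1$. Computing $\Exp\,\Psi_h\Psi_{1+a}$ for the new process by means of (A), we obtain \eqref{av} with $\chi_B\Pi^{X,W_n}\chi_B$ in place of $\Pi^X_B$.

Both sides are polynomials when $A$ ranges over the operators in a fixed finite-dimensional subspace, so self-adjointness can be dropped. Let $n\to\infty$, and then approximate a bounded $A$ by its finite-dimensional compressions. Both limits are justified by uniform integrability. Indeed, $|\det(1+AK)|\le\exp(\|A\|\tr K)$, the traces that occur are conditional expectations of $\#(X\cap B)$, and the number of particles in a bounded set has all exponential moments.

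For uniqueness, take $A$ of rank one and note that the integrals of the functionals $\Psi_h$ determine a finite complex measure on $\Conf(E\setminus B)$. \qed

\begin{corollary}\label{rigid}
Let $\Pi$ be rigid. Almost surely the following holds.
\begin{enumerate}
\item The operator $\Pi^X_B$ is the projection onto a subspace $V(X,B)\subset L_2(B)$ of dimension $\#(X\cap B)$.
\item We have $\Pi^{X,W_n}f\to\Pi^X_Bf$ for all $f\in L_2(B)$.
\item If $B'\supset B$ is bounded, then
\begin{equation}\label{consistent}
V(X,B)=\chi_B\{f\in V(X,B'):\ f=0\text{ on }X\cap(B'\setminus B)\}.
\end{equation}
\end{enumerate}
\end{corollary}

Proof. The conditional variance of $\#(X\cap B)$ equals $\tr(\Pi^X_B-(\Pi^X_B)^2)$ and vanishes. This gives the first claim. The second follows from
$$
\|\chi_{E\setminus B}\Pi^{X,W_n}f\|^2=\langle\Pi^{X,W_n}f,f\rangle-\|\chi_B\Pi^{X,W_n}f\|^2\to0 .
$$
By (A), the right-hand side of \eqref{consistent} is the conditional space on $B$ of the projection $\Pi^X_{B'}$ in $L_2(B')$. Apply \eqref{av} first to $\Pi^X_{B'}$ and $B$, and then to $\Pi$ and $B'$, with the operator $A+(h-1)\chi_{B'}$. We see that the projection onto this space satisfies \eqref{av}, and it remains to use uniqueness. \qed

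\subsection{Coherent pairs}

A {\it wave function} of an $N$-dimensional subspace is the function $\Phi=\det(f_j(x_k))/\sqrt{N!}$, where $f_j$ is an orthonormal basis. It is defined up to a unimodular constant, and $|\Phi|^2$ is the density of the induced measure. Let $\Prob_1\wedge\Prob_2$ denote the minimum of the two measures.

Call $\Pi_1,\Pi_2$ {\it coherent} if, for every $m$ and $(\Prob_1\wedge\Prob_2)$-almost every $X$, their conditional kernels on $B_m$ are projections whose ranges admit wave functions with $\Phi_1\overline{\Phi_2}\ge0$. Both ranges then have dimension $\#(X\cap B_m)$.

\begin{proposition}\label{coherent}
Formula \eqref{formula} holds for every coherent pair.
\end{proposition}

Proof. Let $B=B_m$. Write $Y=X\setminus B$, let $\overline\Prob_i$ be the law of $Y$ under $\Prob_i$, and let $K_i^Y$ be the conditional kernels. The measure $\sqrt{d\Prob_1d\Prob_2}$ is equivalent to $\Prob_1\wedge\Prob_2$. Disintegrating it, we obtain
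$$
\Hel(\Prob_1,\Prob_2)=\int\langle\Phi^Y_1,\Phi_2^Y\rangle\sqrt{d\overline\Prob_1d\overline\Prob_2}\,(Y),
$$
where the integral is taken over those $Y$ for which the coherence condition holds.

Let $M$ be as in Lemma \ref{variational}, with $M-1$ acting in $L_2(B)$. We have
\begin{multline*}
\langle\Phi^Y_1,\Phi_2^Y\rangle=\bigl\langle (M^{1/2})^{\otimes N}\Phi^Y_1,(M^{-1/2})^{\otimes N}\Phi_2^Y\bigr\rangle\le\\
\le\det(1+(M-1)K_1^Y)^{1/2}\det(1+(M^{-1}-1)K_2^Y)^{1/2}.
\end{multline*}
Both determinants are nonnegative for all $Y$. The Cauchy--Schwarz inequality and \eqref{av} with $h=1$ give
$$
\Hel(\Prob_1,\Prob_2)^2\le\det(1+(M-1)\Pi_1)\det(1+(M^{-1}-1)\Pi_2).
$$
Since $m$ is arbitrary, this extends by continuity to all $M$ of Lemma \ref{variational}. Hence $\Hel\le D$, and Proposition \ref{lower} gives equality. \qed

\section{Proof of Theorems \ref{cheb} and \ref{mult}}

\subsection{Proof of Theorem \ref{cheb}}

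Two Chebyshev subspaces of the same dimension have wave functions with $\Phi_1\overline{\Phi_2}\ge0$. By Propositions \ref{coherent} and \ref{alternative}, it suffices to prove the following

\begin{lemma}
If $\Pi$ is a rigid Chebyshev projection, then the spaces $V(X,B_m)$ are almost surely Chebyshev.
\end{lemma}

Proof. Let $B=B_m$. Take two families $I_1<\dots<I_N$ and $I_1'<\dots<I_N'$ of disjoint half-open rational intervals, intersected with $B$, and set
$$
Mf=\sum_j\langle f,\chi_{I_j'}\rangle\chi_{I_j}.
$$
For a trace-class operator $K$ in $L_2(B)$, the function $\det(1-K+tMK)$ is a polynomial in $t$ of degree at most $N$. Let $q(K)$ be the coefficient of $t^N$. If $K$ is the projection onto a subspace $V$, then $q(K)=0$ unless $\dim V=N$, in which case
$$
q(K)=N!\int_{I_1'\times\dots\times I_N'}\Phi\,d\mu^{\otimes N}\cdot\int_{I_1\times\dots\times I_N}\overline\Phi\,d\mu^{\otimes N}.
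$$
Thus $V$ is Chebyshev if and only if all these countably many numbers $q(K)$ are nonnegative.

If $L$ is itself a finite-dimensional Chebyshev space, the conditional wave function is obtained from that of $L$ by fixing the variables that lie outside $B$ and normalizing. These variables lie outside the interval $(-m,m)$. The sign is therefore constant for $x_1<\dots<x_N$, and $q(\Pi^X_B)\ge0$.

In general, take disjoint bounded sets $C_1,\dots,C_l\subset E\setminus B$. Let $h$ be equal to $z_i$ on $C_i$ and to $1$ elsewhere. By \eqref{av}, the expectation
$$
\Exp\Bigl[q(\Pi_B^X)\prod_i z_i^{\#(X\cap C_i)}\Bigr]
$$
is the coefficient of $t^N$ in $\det(1+(tM-\chi_B+h-1)\Pi)$. This entire function of $z_1,\dots,z_l$ is the locally uniform limit of the corresponding functions for the approximating Chebyshev subspaces. Its Taylor coefficients are therefore nonnegative. Hence the measure $q(\Pi^X_B)\Prob_\Pi$ is nonnegative on an algebra generating $\sigma(X\setminus B)$, and $q(\Pi^X_B)\ge0$ almost surely. \qed

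\subsection{Proof of Theorem \ref{mult}}

Let $B=B_m$, let $X$ be typical for both measures, and let $V=V_1(X,B)$. Write $K_n$ and $K_n'$ for the projections onto $L_1^{X,W_n}$ and $L_2^{X,W_n}=gL_1^{X,W_n}$. We use the second claim of Corollary \ref{rigid}.

If $f\in V$, then the vectors $gK_nf$ lie in the range of $K_n'$ and tend to $gf$, so $K_n'(gf)\to gf$. If $f\in L_2(B)$ is orthogonal to $gV$, then the vectors $g^{-1}(1-K_n)gf$ lie in the kernel of $K_n'$ and tend to $f$, so $K_n'f\to0$. The conditional kernel of $\Pi_2$ is consequently the projection onto $gV$. Its wave function is proportional to $\Phi_1\prod g(x_k)$. The pair is thus coherent, and \eqref{formula} holds.

Since $\langle gf,f\rangle>0$ for $f\ne0$, the spaces $L_1\cap L_2^\perp$ and $L_1^\perp\cap L_2$ are trivial. Therefore $D>0$ if and only if $(1-\Pi_1)\Pi_2$ and $\Pi_1(1-\Pi_2)$ are Hilbert--Schmidt. As $L_2^\perp=g^{-1}L_1^\perp$, this means that $(1-\Pi_1)g\Pi_1$ and $\Pi_1g^{-1}(1-\Pi_1)$ are Hilbert--Schmidt. Each of these conditions says that $[g,\Pi_1]$ is Hilbert--Schmidt, and Theorem \ref{mult} follows. \qed

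\section{The division property and proof of Theorem \ref{main}}

\subsection{Reduction to rigid projections with the division property}

\begin{lemma}\label{integrable}
An integrable projection is rigid and has the division property.
\end{lemma}

Proof. Let $R(x)=(x-w)^{-1}$ with $w\notin\mathbb R$. The commutator $[\Pi,R]$ has kernel $R(x)R(y)(x-y)\Pi(x,y)$ and so has rank at most two. Its rank is the sum of the ranks of $\Pi R(1-\Pi)$ and $(1-\Pi)R\Pi$. Since $\Pi$ is real, these two operators are transposes of one another. Each therefore has rank at most one, which is the division property with $p=w$.

The function $f_T(x)=T^2/(x^2+T^2)$ is a linear combination of two such resolvents. Hence $[\Pi,f_T]$ has rank at most four and norm at most one. The function $\eta_T=\min(1,\max(0,3f_T-1))$ has compact support and equals $1$ for $|x|\le T/2$. Moreover,
$$
\iint|\eta_T(x)-\eta_T(y)|^2|\Pi(x,y)|^2d\mu(x) d\mu(y)\le9\|[\Pi,f_T]\|_{HS}^2\le36 .
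$$
The kernels $(\eta_T(x)-\eta_T(y))\Pi(x,y)$ therefore tend to zero weakly in $L_2(E\times E)$ as $T\to\infty$. By Mazur's lemma, suitable convex combinations tend to zero in norm. We obtain compactly supported functions $\eta$, equal to $1$ on a prescribed bounded set $B$, for which
$$
\Var\sum_{x\in X}\eta(x)=\frac12\iint|\eta(x)-\eta(y)|^2|\Pi(x,y)|^2d\mu(x) d\mu(y)
$$
is arbitrarily small. As in \cite{GP}, it follows that $\#(X\cap B)$ is an $L_2$-limit of functions of $X\setminus B$. \qed

\subsection{Conditional spaces}

\begin{proposition}\label{ope}
Let $\Pi$ be nondegenerate and rigid, and let it have the division property. Almost surely, for every $m$ we have
$$
V(X,B_m)=\rho\,\Pol_N,\qquad N=\#(X\cap B_m),
$$
where $\rho\ne0$ almost everywhere on $B_m$. For all large $m$ we also have $0<N<\dim L_2(B_m)$. In particular, $\Pi$ is tolerant.
\end{proposition}

Proof. By \eqref{consistent} it suffices to consider large $m$, so we assume that $|z-p|\ge1$ outside $B=B_m$. Write $V=V(X,B)$.

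{\it The First Step: A Hyperplane of $V$ Is Mapped into $V$ by $z$.}

Assume $N\ge1$. Division by $z-p$ is a bounded operator from $L'$ to $L$ by the closed graph theorem. By separability, it agrees with pointwise division outside a fixed null set, which $X$ almost surely avoids. Thus each space $L^{X,W_n}$ has a subspace $L_n'$ of codimension at most one such that $L_n'/(z-p)\subset L^{X,W_n}$.

Write $K_n=\Pi^{X,W_n}$ and choose hyperplanes $V_n'\subset V$ with $K_nV_n'\subset L_n'$. Along a subsequence they converge to a hyperplane $V'$. Let $f\in V'$. By Corollary \ref{rigid} there are $f_n\in L_n'$ with $f_n\to f$. The functions $h_n=f_n/(z-p)$ satisfy $K_nh_n=h_n$ and $\chi_{E\setminus B}h_n\to0$. Since $\chi_BK_n\chi_B\to\Pi_B^X$ in norm, we can write
$$
\chi_Bh_n=v_n+e_n,\qquad v_n\in V,\qquad \|e_n\|=o(1+\|v_n\|).
$$
Consequently $(z-p)v_n=f+o(1+\|v_n\|)$. Multiplication by $z-p$ is injective, and hence bounded below on $V$. The $v_n$ are therefore bounded, and any limit point $v\in V$ satisfies $(z-p)v=f$. Thus $V'/(z-p)$ is a hyperplane of $V$ that is mapped into $V$ by $z$.

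{\it The Second Step: The Algebraic Form of $V$.}

Set $U_k=\{f:\ f,zf,\dots,z^kf\in V\}$. By the first step, $U_{k+1}$ has codimension at most one in $U_k$. Let $d$ be the first index with $U_d=U_{d+1}$. The space $U_d$ has dimension $N-d$ and is invariant under $z$. It is therefore $L_2(S)$ for a finite set $S$ of atoms.

If $d\ge1$, choose $\rho\in U_{d-1}\setminus U_d$ vanishing on $S$; if $d=0$, put $\rho=0$. For $j<d$ we have $z^j\rho\in U_{d-1-j}\setminus U_{d-j}$, whence
\begin{equation}\label{form}
V=L_2(S)\oplus\rho\,\Pol_d .
\end{equation}
If $d\ge1$, then $z^d\rho\notin V$, so that $\dim L_2(\{\rho\ne0\})>d$.

{\it The Third Step: No Part of $B$ Is Frozen.}

Set
$$
G_m=\{x\in B_m:\ \Pi^X_{B_m}(x,x)>0,\ \ \Pi^X_{B_m}(x,x)\mu(\{x\})<1\}.
$$
By \eqref{form}, $G_m=\{\rho\ne0\}$; all equalities of sets are up to null sets. Let $m'>m$, and apply \eqref{consistent} to the representation \eqref{form} for $B_{m'}$, with data $S',\rho'$. We find
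$$
V(X,B_m)=L_2(S'\cap B_m)\oplus\chi_{B_m}\rho' q\,\Pol_k
$$
for some $k\ge0$ and a polynomial $q$ without zeros in $B_m$. Hence $G_m$ is either null for all $m'$, or equal to $G_{m'}\cap B_m$ for all $m'$.

For almost every $x$, the conditional intensities $\Pi^X_{B_m}(x,x)$ form a reverse martingale in $m$. By tail triviality they converge almost surely to $\Pi(x,x)$. Nondegeneracy now gives $\bigcup_m G_m=E$, and therefore $G_m=B_m$ for all large $m$. For these $m$ the set $S$ is empty, $\rho\ne0$ almost everywhere, and $0<N<\dim L_2(B_m)$.

The conditional density on $B_m$ is thus proportional to
$$
\prod_{j<k}|x_j-x_k|^2\prod_j|\rho(x_j)|^2,
$$
and tolerance follows. \qed

\subsection{Completion of the proof of Theorem \ref{main}}

By Lemma \ref{integrable} and Proposition \ref{ope}, both projections are rigid and tolerant. Suppose first that $\Prob_1\perp\Prob_2$. Then $D(\Pi_1,u\Pi_2\bar u)=0$ for every gauge by Proposition \ref{lower}, and the relation $\Pi_1\approx u\Pi_2\bar u$ is impossible by Proposition \ref{alternative}. In this case the theorem is proved.

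Otherwise the measures are equivalent by Proposition \ref{alternative}. By Proposition \ref{ope}, almost surely
$$
V_2(X,B_m)=g_m^X\,V_1(X,B_m),
$$
where $g^X_m$ is a nonvanishing function on $B_m$.

If $0<N<\dim L_2(B_m)$, this function is unique up to a constant factor. Indeed, a function that maps $\rho\,\Pol_N$ into itself is a polynomial $q$ of degree $k<N$. If $k\ge1$, the polynomial $z^{N-k}q$ of degree $N$ agrees almost everywhere on $B_m$ with a polynomial of smaller degree. This is impossible when $\dim L_2(B_m)>N$.

For large $m$, the function $g^X_m(x)/g_m^X(y)$ on $B_m\times B_m$ is therefore determined by $X\setminus B_m$. By \eqref{consistent}, it is the restriction of the corresponding function for $m+1$. The limit as $m\to\infty$ is a tail-measurable random element of the Polish space of measurable functions on $E\times E$, and so it is almost surely constant. We obtain a nonrandom nonvanishing function $g$ such that almost surely
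\begin{equation}\label{gv}
V_2(X,B_m)=g\,V_1(X,B_m)
\end{equation}
for all large $m$, and then, by \eqref{consistent}, for all $m$.

Comparing the conditional densities, we get the third claim of the theorem. Now put $u=\bar g/|g|$. By \eqref{gv}, the conditional spaces of $u\Pi_2\bar u$ are $|g|V_1(X,B_m)$. The projections $\Pi_1$ and $u\Pi_2\bar u$ are thus coherent, and Proposition \ref{coherent} gives
$$
D(\Pi_1,u\Pi_2\bar u)=\Hel(\Prob_1,\Prob_2)>0 .
$$
In particular, $\Pi_1\approx u\Pi_2\bar u$. By Proposition \ref{lower}, no other gauge gives a larger value. This concludes the proof of Theorem \ref{main}. \qed

\section{The infinite Bessel process. Proof of Corollary \ref{debranges} and Theorem \ref{quasi}}

\subsection{Proof of Corollary \ref{debranges}}

We start with two observations that will also be used for Theorem \ref{quasi}. Let $S_f=\sum_{x\in X}f(x)$. If $\Prob_1,\Prob_2$ are not mutually singular, then for all real bounded $f$ with bounded support we have
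\begin{equation}\label{means}
(\Exp_1S_f-\Exp_2S_f)^2\le C(\Var_1S_f+\Var_2S_f),
\end{equation}
with $C$ independent of $f$. Indeed, the left-hand side is at most $2(S_f-\Exp_1S_f)^2+2(S_f-\Exp_2S_f)^2$, and we integrate against $\Prob_1\wedge\Prob_2$.

Next, for $w\in C^1(\mathbb R)$,
\begin{equation}\label{dual}
\Bigl|\int fw'\Bigr|\le C\|f\|_{1/2}\ \text{ for all }f\in C_c^\infty(\mathbb R)
\quad\Longrightarrow\quad\|w\|_{1/2}<+\infty .
\end{equation}
Indeed, $\|f\|^2_{1/2}$ is a multiple of $\int|\xi||\hat f|^2d\xi$. By the Riesz theorem, the Fourier transform of $w'$ is a function $v$ with $\int|v|^2|\xi|^{-1}d\xi<\infty$. Plancherel's theorem for the increments $w(\cdot+t)-w$ shows that this integral is a multiple of $\|w\|_{1/2}^2$.

The projections $\Pi_{\varphi_i}$ are integrable and nondegenerate, with intensities $\varphi_i'/\pi$. Put $w=\varphi_2-\varphi_1$. Since $\Var_iS_f\le\|f\|^2_{1/2}$, it follows from \eqref{means} and \eqref{dual} that the measures are singular if $\|w\|_{1/2}=\infty$.

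Let $\|w\|_{1/2}<\infty$. Write $P^\psi=e^{i\psi}P_+e^{-i\psi}$, where $P_+$ is the projection onto the Hardy space. Then $P^{-\varphi}$ is the orthogonal sum of $\Pi_\varphi$ and $P^\varphi$. The kernel of $P_+$ gives
$$
\|P^\psi-P^{\psi'}\|_{HS}\le\|\psi-\psi'\|_{1/2}.
$$
Deforming $\varphi_1$ linearly into $\varphi_2$, we see that $P^{\pm\varphi_1}\approx P^{\pm\varphi_2}$. By the additivity of the index, $\Pi_{\varphi_1}\approx\Pi_{\varphi_2}$, and Theorem \ref{main} gives equivalence. \qed

\subsection{The projection attached to the infinite Bessel process}

For $\sigma>-1$ let $\scrJ_\sigma$ be the Bessel projection and $L^{(\sigma)}$ its range. Let $H^{(s)}$ be the space of functions that defines $\mathbb B^{(s)}$; for $s>-1$ it is $L^{(s)}$. In the coordinate $x$ of \cite{B3} put $g(x)=e^{-x}$. We recall the following facts from \cite[Section 1]{B1} and \cite[Proposition 2.5]{B3}.
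\begin{enumerate}
\item The functional $\Psi_g$ is $\mathbb B^{(s)}$-almost surely positive. The measure $\Psi_g\mathbb B^{(s)}$ is proportional to $\Prob_{\Pi_s}$, where $\Pi_s$ is the projection onto $\sqrt g\,H^{(s)}$.
\item If $\sigma>-1$ and $(\sigma-s)/2$ is a nonnegative integer, then $L^{(\sigma)}$ is a subspace of $H^{(s)}$ of codimension $(\sigma-s)/2$. Furthermore, $\int\min(x,1)\scrJ_\sigma(x,x)dx<\infty$.
\item In the coordinate $y=4/x$, the operator $\Pi_s$ is a limit, in trace norm on every interval $[0,R]$, of projections onto spaces $\rho_n\Pol_n$ with $\rho_n>0$.
\end{enumerate}

\begin{proposition}\label{bessel}
The projection $\Pi_s$ is Chebyshev, rigid and tolerant. For $\sigma$ as above, $\Pi_s-\scrJ_\sigma$ is Hilbert--Schmidt and $\ind(\Pi_s,\scrJ_\sigma)=(\sigma-s)/2$.
\end{proposition}

Proof. By the third fact, $\Pi_s$ is Chebyshev. By the Christoffel--Darboux formula, $(y-y')\Pi_s(y,y')$ is a limit of real antisymmetric kernels of rank two, so $\Pi_s$ is integrable on $[0,+\infty)$. It is nondegenerate, since its range contains nonzero analytic functions. Lemma \ref{integrable} and Proposition \ref{ope} give rigidity and tolerance.

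For $0\le\tau\le1$ let $T_\tau\colon L^{(\sigma)}\to L_2$ be the multiplication by $1+\tau(\sqrt g-1)$. It is injective and, by the second fact, differs from the inclusion by a Hilbert--Schmidt operator. It is therefore bounded below. The projections $T_\tau(T_\tau^*T_\tau)^{-1}T_\tau^*$ form a path, continuous in the Hilbert--Schmidt norm, from $\scrJ_\sigma$ to the projection onto $\sqrt g\,L^{(\sigma)}$. The latter space has codimension $(\sigma-s)/2$ in the range of $\Pi_s$. \qed

From now on we use the coordinate $t=\sqrt y$ and take $\sigma\ge1$. With $a(t)=\sqrt tJ_{\sigma+1}(t)$ and $b(t)=\sqrt tJ_\sigma(t)$, the Bessel kernel reads
$$
\scrJ_\sigma(t,t')=\frac{a(t)b(t')-a(t')b(t)}{2(t-t')}+\frac{a(t)b(t')+a(t')b(t)}{2(t+t')} .
$$
Let $\alpha=\pi\sigma/2+\pi/4$. The functions $a$ and $b$ differ from $\sqrt{2/\pi}\sin(t-\alpha)$ and $\sqrt{2/\pi}\cos(t-\alpha)$ by terms that are $O((1+t)^{-1})$ together with their derivatives. Hence
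\begin{equation}\label{asympt}
\scrJ_\sigma(t,t')=k(t-t')+k_\sigma(t+t')+O\left(\frac{(1+t)^{-1}+(1+t')^{-1}}{1+|t-t'|}\right),
\end{equation}
where
$$
k(v)=\frac{\sin v}{\pi v},\qquad k_\sigma(v)=-\frac{\cos(v-\pi\sigma)}{\pi(1+v)} .
$$
The remainder in \eqref{asympt} is square-integrable.

{\bf Remark.} This recovers the singularity theorem of \cite{B3} without Pickrell measures. If $s_1-s_2\notin2\mathbb Z$, then $\Pi_{s_1}-\Pi_{s_2}$ is not Hilbert--Schmidt by \eqref{asympt}. If $s_1-s_2$ is a nonzero even integer, the index is not zero. In both cases $\mathbb B^{(s_1)}\perp\mathbb B^{(s_2)}$ by Theorem \ref{cheb}.

\subsection{Proof of Theorem \ref{quasi}}

Condition \eqref{cond} does not depend on the choice of scale, so we take the sine kernel to be $k(t-t')$.

{\it The First Step: Reduction to an Operator Condition.}

Equivalent point processes have equivalent intensity measures. The absolute continuity of $F$ and $F^{-1}$ is therefore necessary, and we assume it. Set $r=\sqrt{F'}$ and $U_Ff=r\cdot(f\circ F)$. The map $F^{-1}$ takes $\Prob_\Pi$ to the measure induced by $\Pi_F=U_F\Pi U_F^*$, whose kernel is $r(t)r(t')\Pi(F(t),F(t'))$. This operation preserves rigidity, tolerance and the Chebyshev property.

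The sine projection is integrable and nondegenerate. It is also Chebyshev, being the limit of the projections onto the trigonometric polynomials of period $\pi(2n+1)$ and degree at most $n$, restricted to the period centred at zero. Thus Theorem \ref{cheb} applies both to it and to $\Pi_s$, and $F$ preserves the class of $\mathbb B$ if and only if
\begin{equation}\label{op}
\Pi_F\approx\Pi .
\end{equation}
By the additivity of the index, \eqref{op} is unaffected if $\Pi$ is replaced by a projection that differs from it by a Hilbert--Schmidt operator. By Proposition \ref{bessel}, we may assume that $\Pi$ is the sine projection or $\scrJ_\sigma$ with $\sigma\ge1$. It remains to show that \eqref{op} is equivalent to \eqref{cond}.

Put $\rho=r-1$, so that $h'=2\rho+\rho^2$. If $\rho\in L_2$, then
$$
|h(t)-h(t')|\le|t-t'|/2+3\|\rho\|^2 .
$$
Consequently the maps $F_\tau(t)=t+\tau h(t)$, $0\le\tau\le1$, satisfy
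\begin{equation}\label{bilip}
1+|F_\tau(t)-F_\tau(t')|\ge c(1+|t-t'|)
\end{equation}
with $c>0$ independent of $\tau$.

{\it The Second Step: Sufficiency.}

Assume \eqref{cond}, and put $r_\tau=\sqrt{F_\tau'}$. We have $|r_\tau-1|\le|\rho|$ and $|k(v)|+|k'(v)|\le C/(1+|v|)$. By \eqref{bilip} and the mean value theorem,
\begin{multline*}
\bigl|r_\tau(t)r_\tau(t')k(F_\tau(t)-F_\tau(t'))-k(t-t')\bigr|\le\\
\le C\,\frac{|\rho(t)|+|\rho(t')|+|\rho(t)\rho(t')|+|h(t)-h(t')|}{1+|t-t'|}.
\end{multline*}
The right-hand side is square-integrable and does not depend on $\tau$. In the Bessel case $F$ is odd, so the same estimate, with $t'$ replaced by $-t'$, applies to $k_\sigma(t+t')$. The remainder in \eqref{asympt} is a Hilbert--Schmidt operator, and the unitary operators $U_{F_\tau}$ depend strongly continuously on $\tau$. Thus $\tau\mapsto\Pi_{F_\tau}-\Pi$ is a continuous path of Hilbert--Schmidt operators starting at zero, and \eqref{op} follows.

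{\it The Third Step: Convergence of the First Integral.}

Assume \eqref{op}. Divide $E$ into intervals $I$ of length $\ell=1/100$, and write $\|\cdot\|_I$ for the norm in $L_2(I)$ or $L_2(I\times I)$. We have
$$
\sum_I\|\Pi_F-\Pi\|_I^2<\infty,\qquad \|\Pi_F\|_I=\|\Pi\|_{F(I)} .
$$
The kernel $\Pi(t,t')-k(t-t')$ is square-integrable on the strip $|t-t'|\le1$. The norm of $k(t-t')$ on the square of an interval is a strictly increasing function of its length. It follows that $|F(I)|\le2\ell$ for all but finitely many $I$, and then that
$$
\sum_I\varepsilon_I^2<\infty,\qquad \varepsilon_I=\bigl\|r(t)r(t')k(F(t)-F(t'))-k(t-t')\bigr\|_I .
$$
If $|F(I)|\le2\ell$, then on $I\times I$ we have $k(F(t)-F(t'))\ge1/4$ and
$$
|k(F(t)-F(t'))-k(t-t')|\le\int_I|r^2-1|\le3\sqrt\ell\,\|\rho\|_I .
$$
We also have
$$
\|r(t)r(t')-1\|_I^2\ge\tfrac12\|r-1\|_I^2\|r+1\|_I^2\ge\tfrac\ell2\|\rho\|_I^2 .
$$
Therefore $\varepsilon_I\ge\bigl(\frac14\sqrt{\ell/2}-3\ell^{3/2}\bigr)\|\rho\|_I$. The constant is positive, whence $\rho\in L_2$.

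{\it The Fourth Step: Convergence of the Second Integral.}

By \eqref{op} and Proposition \ref{alternative}, the measures $\Prob_\Pi$ and $\Prob_{\Pi_F}$ are equivalent, so \eqref{means} applies. The difference of their intensities is $H'$, where
$$
H(t)=\int_t^{F(t)}\Pi(v,v)\,dv .
$$
In the sine case $\pi H=h$. In the Bessel case extend $H$ to an odd function. Then \eqref{asympt} and \eqref{bilip} give $|\pi H-h|\le C|h|/(1+|t|)$. This is square-integrable by Hardy's inequality, since $h(0)=0$ and $h'\in L_2+L_1$.

Fix an even smooth probability density $\psi$ supported on $[-1,1]$, and let $f\in C_c^\infty(\mathbb R)$ be real. We have $|\Pi(t,t')|\le C/(1+|t-t'|)$, and the function $F'*\psi$ is bounded. By \eqref{bilip} and Jensen's inequality, the variance of $S_{f*\psi}$ under either measure is at most $C\|f\|_{1/2}^2$. Thus \eqref{means} gives
$$
\Bigl|\int_{\mathbb R}f\,(H*\psi)'\Bigr|\le C\|f\|_{1/2}.
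$$
In the Bessel case we obtain this first for even $f$, and the odd part of $f$ does not contribute to the integral. By \eqref{dual}, $\|H*\psi\|_{1/2}<\infty$.

Finally, $|h-h*\psi|\le|h'|*\chi_{[-1,1]}\in L_2$. The function $h$ is therefore the sum of $\pi H*\psi$ and a function in $L_2$. For each of the two summands the second integral in \eqref{cond} converges. This concludes the proof of Theorem \ref{quasi}. \qed

\begin{thebibliography}{99}

\bibitem{Al} P.~M.~Alberti, A note on the transition probability over $C^*$-algebras, Lett. Math. Phys. 7 (1983), 25--32.

\bibitem{ASS} J.~Avron, R.~Seiler, B.~Simon, The index of a pair of projections, J. Funct. Anal. 120 (1994), 220--237.

\bibitem{Ba} Y.~Baraud, Estimation of the density of a determinantal process, Confluentes Math. 5 (2013).

\bibitem{BO} A.~Borodin, G.~Olshanski, Infinite random matrices and ergodic measures, Comm. Math. Phys. 223 (2001), 87--123.

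\bibitem{B1} A.~I.~Bufetov, Infinite determinantal measures and the ergodic decomposition of infinite Pickrell measures I. Construction of infinite determinantal measures, arXiv:1312.3161.

\bibitem{B3} A.~I.~Bufetov, Infinite determinantal measures and the ergodic decomposition of infinite Pickrell measures III. The infinite Bessel process as the limit of radial parts of finite-dimensional projections of infinite Pickrell measures, arXiv:1610.04646.

\bibitem{BRig} A.~I.~Bufetov, Rigidity of determinantal point processes with the Airy, the Bessel and the Gamma kernel, Bull. Math. Sci. 6 (2016), 163--172.

\bibitem{BQuasi} A.~I.~Bufetov, Quasi-symmetries of determinantal point processes, Ann. Probab. 46 (2018), 956--1003.

\bibitem{BCond} A.~I.~Bufetov, Conditional measures of determinantal point processes, Funct. Anal. Appl. 54 (2020), 7--20.

\bibitem{BQ} A.~I.~Bufetov, Y.~Qiu, Determinantal point processes associated with Hilbert spaces of holomorphic functions, Comm. Math. Phys. 351 (2017), 1--44.

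\bibitem{BQS} A.~I.~Bufetov, Y.~Qiu, A.~Shamov, Kernels of conditional determinantal measures and the Lyons--Peres completeness conjecture, J. Eur. Math. Soc. 23 (2021), 1477--1519.

\bibitem{BS} A.~I.~Bufetov, T.~Shirai, Quasi-symmetries and rigidity for determinantal point processes associated with de Branges spaces, Proc. Japan Acad. Ser. A 93 (2017), 1--5.

\bib
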